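\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\cQ{{\mathcal Q}}
\def\cX{{\mathcal X}}
\def\sL{{\mathscr L}}
\def\sO{{\mathscr O}}
\def\fg{{\mathfrak g}}
\def\ord{\operatorname{ord}}
\def\val{\operatorname{val}}
\def\Sym{\operatorname{Sym}}
\def\Spec{\operatorname{Spec}}
\def\trdeg{\operatorname{trdeg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{sit}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The strong maximal rank conjecture in the injective range]{The strong maximal rank conjecture for quadrics in the injective range}
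\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a general curve of genus $g$, the quadratic relations satisfied by linear series of degree $d$ and dimension $r\geq 2$ depend on at most $(r-1)(d-g-r/2)-1$ parameters, which is the expected number. There is no restriction on the genus, the degree, the rank of the quadric, or the characteristic. This proves the Aprodu--Farkas strong maximal rank conjecture for quadrics throughout the injective range. It also shows that every component of the space of nondegenerate maps from a general curve to a smooth quadric has the expected dimension. The proof follows a single relation along a chain of elliptic curves, and bounds the transcendence degree of its leading coefficients by a combinatorial potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many of the important effective divisors on the moduli space $\cM_g$ consist of curves carrying a linear series which a general curve should not have. The first thing to prove about such a locus is that a general curve does avoid it. For the Brill--Noether divisors, this is the Brill--Noether theorem. For the divisors with which Farkas, Jensen and Payne \cite{fjp} showed that $\cM_{22}$ and $\cM_{23}$ are of general type, it is the statement that a general curve of genus $g=22$ or $23$ has no $\fg^6_{g+3}$ whose image lies on a quadric. That statement is the main theorem of Liu, Osserman, Teixidor i Bigas and Zhang \cite{lotz}, and was found independently by Jensen and Payne \cite{jp3}. We prove a dimension theorem, valid for all $g,r,d$, of which it is a special case.

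We work over an algebraically closed field of any characteristic. A linear series $(L,V)$ of dimension $r$ and degree $d$ on a smooth projective curve $X$ of genus $g$ has a multiplication map
\begin{equation}\label{eq:mult}
\Sym^2V\to\Gamma(X,L^{\otimes2}).
\end{equation}

\begin{defn}\label{defn:Q}
A \textbf{relation} is a nonzero element of the kernel of \eqref{eq:mult}. For $r\geq2$, let $\cQ^r_d(X)$ be the set of pairs $(L,[q])$ such that $q\in\Sym^2\Gamma(X,L)$, taken up to scalar, is a relation for some $\fg^r_d$ with underlying line bundle $L$.
\end{defn}

The set $\cQ^r_d(X)$ is projective in a natural way; see \S\ref{sec:proofs}. Write
$$\rho=g-(r+1)(g-d+r),\qquad \Delta=\binom{r+2}{2}-(2d+1-g).$$
A count of parameters and equations gives the expected dimension
$$\epsilon(g,r,d):=\rho+\Delta-1=(r-1)\left(d-g-\frac r2\right)-1.$$
Our main theorem says that it is never exceeded.

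\begin{thm}\label{thm:main}
Let $X$ be a general curve of genus $g$. For every $r\geq2$ and every $d$,
$$\dim\cQ^r_d(X)\leq\epsilon(g,r,d).$$
When the right side is negative, that is, when $d\leq g+r/2$, this means that $\cQ^r_d(X)$ is empty.
\end{thm}

The theorem of \cite{lotz} and \cite{jp3} is the case $r=6$, $d=g+3$, $g\in\{22,23\}$, where $\epsilon=-1$. Its context is the following conjecture, which is the case of quadrics in Conjecture 5.4 of \cite{af}.

\begin{conj}[Aprodu--Farkas]\label{conj:smrc}
Suppose $0\leq\rho<r-2$. On a general curve $X$ of genus $g$, the locus in $G^r_d(X)$ where \eqref{eq:mult} does not have maximal rank has codimension $1+|\Delta|$, and is empty if $1+|\Delta|>\rho$.
\end{conj}

The cases $\Delta\leq0$ form the \textbf{injective range}. There, Farkas and Ortega \cite{fo} conjectured the emptiness statement without assuming $\rho<r-2$.

For $\rho=0$, Conjecture \ref{conj:smrc} follows from the maximal rank theorem, proved for quadrics in \cite{bal}, \cite{jp2}, \cite{lotz1} and in all degrees by Larson \cite{lar}. For $\rho>0$, emptiness in the injective range was known when $d\leq g+1$ by Teixidor i Bigas \cite{tei}, when $r=4$, $d=g+2$ and $g\geq11$ is odd by Bakker and Farkas \cite{bf}, and in a few individual cases such as the two above. Robu \cite{rob} recently settled $r=3$, and found one component of the expected dimension in many other cases. Lian \cite{lian} then proved, in characteristic $0$ and for $r\geq4$, that a general curve has a nondegenerate map $f$ of degree $d$ to a smooth quadric $Q\subset\PP^r$ with $H^1(f^*T_Q)=0$ if and only if $\rho\geq0$ and $d>g+r/2$. Theorem \ref{thm:main} controls all components, and gives the following.

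\begin{cor}\label{cor:smrc}
Suppose $r\geq2$, $\rho\geq0$ and $\Delta\leq0$, and let $X$ be a general curve. Let $G^\circ\subseteq G^r_d(X)$ be the open set of series which are complete or satisfy $h^1(L)\leq1$. Then every component of the locus in $G^\circ$ where \eqref{eq:mult} is not injective has codimension exactly $1+|\Delta|$, and at its general point the kernel has dimension $1$.

If $\rho<r-2$ then $G^\circ=G^r_d(X)$. Thus Conjecture \ref{conj:smrc} holds throughout the injective range.
\end{cor}

In characteristic $0$, Lian's theorem adds that in these cases of the conjecture the locus is nonempty whenever its expected dimension is nonnegative. Our second corollary answers two questions left open in the introduction of \cite{lian}.

\begin{cor}\label{cor:maps}
Let $Q\subset\PP^r$ be a smooth quadric, with $r\geq2$, and let $X$ be a general curve of genus $g$. Every component of the space of nondegenerate maps $X\to Q$ of degree $d$ has the expected dimension $(r-1)(d+1-g)$. This space is empty if $d\leq g+r/2$.
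\end{cor}

As in \cite{lotz}, we degenerate to a chain of genus-$1$ curves. The arguments of \cite{lotz} and \cite{jp3} exhibit enough independent products of sections, which requires a classification of degenerations that grows quickly with $\rho$. We instead follow one relation along the chain and record only its leading term. Following the order of vanishing of a tensor is the method of Eisenbud and Harris \cite{eh1}, applied to \eqref{eq:mult} in \cite{tei}. From \cite{lotz} we take the observation that moving the nodes on a component moves the linear conditions which that component imposes on a relation.

To these ideas we add three ingredients. First, we measure the leading coefficients of the relation by their transcendence degree over the moduli of the components already passed. Second, we bound this number by a potential which depends only on orders of vanishing, and which cannot decrease when the linear series degenerates. Third, we turn the dimension bound into a nonexistence statement, by regarding a relation as a curve in $X\times X$ and forcing that curve through prescribed points.

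The paper is organized as follows. In \S\ref{sec:nondegen} we prove a linear independence statement on an elliptic curve. In \S\ref{sec:setup} we describe limits of relations on a chain. The potential is constructed in \S\ref{sec:potential}, and in \S\ref{sec:local} we compare it with the transcendence degree, one component at a time. The main results are deduced in \S\ref{sec:proofs}.

\begin{rem}\label{rem:limits}
We do not prove Conjecture \ref{conj:smrc} when $\Delta>0$. In that range, Theorem \ref{thm:main} shows that the complete series for which \eqref{eq:mult} has cokernel of dimension at least $j$ form a locus of dimension at most $\rho-j$, because each of them has a $\PP^{\Delta+j-1}$ of relations. For $j=1$ this is codimension at least $1$, where the conjecture asks for $1+\Delta$. Also, outside $G^\circ$ we bound the number of parameters of $(L,[q])$, but we do not count the choices of $V$ when the quadric is singular. Such series do not arise in Conjecture \ref{conj:smrc}.
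\end{rem}

\section{A nondegeneracy calculation}\label{sec:nondegen}

Let $k_0$ be the ground field. Fix an elliptic curve $J$ over $k_0$, ordinary if the characteristic is positive, so that $J$ has points of every exact order. By a \textbf{coordinate} we mean a function $x\in k_0(J)$, finite at the origin, which identifies $J/\{\pm1\}$ with $\PP^1$. Thus $x(z)=x(z')$ if and only if $z=\pm z'$. A coordinate can be chosen finite at any given finite set of points of $J$ over any extension field. Changing the coordinate multiplies the ratio $(x(z_0)-x(z))/(x(z_1)-x(z))$ by a factor which depends only on $z_0$ and $z_1$.

The next statement is a form of the first nondegeneracy result of \cite[\S2]{lotz}, and the use of poles at torsion points is taken from there.

\begin{prop}\label{prop:nondegen}
Let $u_0,u_1\geq0$ be integers with $|u_0-u_1|=2$. As $u$ runs over the nonnegative integers with $u\equiv u_0\pmod2$ and $u\neq u_0,u_1$, the rational functions
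$$\lambda_u(z)=\frac{x(u_0z)-x(uz)}{x(u_1z)-x(uz)}$$
on $J$ are linearly independent over every extension field of $k_0$.
\end{prop}

\begin{proof}
Suppose there is a dependence, and let $u$ be the largest index occurring in it. No $\lambda_u$ is zero, so at least two indices occur, and $u\geq2$. The even number $n=u+u_1$ is at least $4$, since $n=2$ would force $u_1=0$ and $u=2=u_0$. Let $z_0$ be a point of exact order $n$. We may assume that $x$ is finite at all multiples of $z_0$.

The denominator of $\lambda_u$ vanishes at $z_0$. Its numerator does not, because $u+u_0=n\pm2$ and $0<|u-u_0|<n$. For any smaller index $u'$ we have $0<|u'-u_1|\leq u'+u_1<n$, so the denominator of $\lambda_{u'}$ does not vanish at $z_0$. Hence exactly one term of the dependence has a pole at $z_0$, which is impossible.
\end{proof}

\section{Limit linear series and limits of relations}\label{sec:setup}

For $q\in\Sym^2V$, the \textbf{polarization} $\widetilde q\in\Gamma(X\times X,L\boxtimes L)$ is defined by the linear rule $ss'\mapsto s\boxtimes s'+s'\boxtimes s$. Polarization is injective on the kernel of \eqref{eq:mult}. Indeed, it is injective on all of $\Sym^2V$ unless the characteristic is $2$. In that case its kernel consists of the squares $s^2$, and these are not relations.

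\begin{sit}\label{sit:chain}
Let $k\supseteq k_0$ be algebraically closed. Let $X_0$ be a chain over $k$ of twice-marked curves $(Z_i,P_i,Q_i)$, $1\leq i\leq N$, with $Q_i$ glued to $P_{i+1}$. Each component is of one of three types:
\begin{itemize}
\item[(E)] $(J,\delta_i,-\delta_i)$, with parameter $\delta_i\in J(k)$;
\item[(R)] $(\PP^1,0,\infty)$, with no parameter;
\item[(M)] $(\PP^1,0,\infty)$ with two further marked points $\zeta_i$ and $1$, and with parameter $\zeta_i$.
\end{itemize}
There are $g$ components of type (E) and $m$ of type (M), and their parameters generate a field of transcendence degree $g+m$ over $k_0$. Let $k_i$ be the algebraic closure in $k$ of the field generated over $k_0$ by the parameters of $Z_1,\dots,Z_i$.

Let $\cX\to\Spec k[[t]]$ be flat and proper, with regular total space, special fiber $X_0$ and smooth generic fiber $X_\eta$. Fix a section $\mathbf Q$ through $Q_N$. For each component of type (M), fix sections $p_i,p_i'$ through $\zeta_i,1$. Finally, let $(L,V)$ be a $\fg^r_d$ on $X_\eta$, with $r\geq2$, and let $q\in\Sym^2V$ be a relation such that $\widetilde q(p_i,p_i')=0$ for each component of type (M).
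\end{sit}

Set $D=d-g$. Since $X_0$ is of compact type, $L(-D\mathbf Q)$ extends to a line bundle $\sL$ on $\cX$ of degree $1$ on the components of type (E) and degree $0$ on the others. We regard elements of $V$ as rational sections of $\sL$. Those which are regular at the generic point of $Z_i$ form a $k[[t]]$-lattice $\Lambda_i\subset V$. Its reduction $V_i=\Lambda_i/t\Lambda_i$ is an $(r+1)$-dimensional space of rational sections of $\sL|_{Z_i}$, regular away from $P_i$ and $Q_i$. Up to a twist, it is the $Z_i$-aspect of the limit linear series of $(L,V)$.

Rescale $q$ so that it lies in $\Sym^2\Lambda_i$ but not in $t\Sym^2\Lambda_i$, and let $q_i\in\Sym^2V_i$ be its reduction. Then $q_i$ is again a relation. On a component of type (M), we have $\widetilde q_i(\zeta_i,1)=0$.

\begin{defn}\label{defn:state}
The \textbf{left slope} of a nonzero $s\in V_i$ is $\ord_{P_i}s$, and its \textbf{right slope} is $-\ord_{Q_i}s$. Choose a basis $s_0,\dots,s_r$ of $V_i$ with distinct left slopes and distinct right slopes; this is possible because any two flags have a common adapted basis. Expand $q_i$ in the monomials $s_js_l$, and call the nonzero summands its \textbf{terms}. The left (respectively, right) \textbf{weight} of a term is the sum of the left (respectively, right) slopes of its two factors.

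The \textbf{state} at $P_i$ is the triple $(A,\gamma,c)$, where:
\begin{itemize}
\item $A$ is the set of left slopes;
\item $\gamma$ is the least left weight of a term;
\item $c=(c_u)_{u\geq0}$, where $c_u$ is the leading coefficient at $P_i$ of the term whose factors have left slopes $(\gamma\pm u)/2$, viewed as a section of $\sL^{\otimes2}|_{Z_i}$. If there is no such term, $c_u=0$.
\end{itemize}
The state at $Q_i$ is defined in the same way, using right slopes, the greatest right weight, and leading coefficients at $Q_i$.
\end{defn}

Leading coefficients are taken with respect to a local parameter and a local trivialization. Changing these rescales $c$, so we regard $c$ as a point of a projective space. Since $q_i$ is a relation,
\begin{equation}\label{eq:sum}
\sum_uc_u=0.
\end{equation}
In particular, at least two terms have weight $\gamma$. Note that two distinct terms of the same left weight, or of the same right weight, have no factor in common.

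If $y$ is a local parameter at $P_i$, the part of $\widetilde q_i$ of lowest total degree at $(P_i,P_i)$ is
\begin{equation}\label{eq:leading}
\sum_uc_u\left(y_1^{(\gamma+u)/2}y_2^{(\gamma-u)/2}+y_1^{(\gamma-u)/2}y_2^{(\gamma+u)/2}\right).
\end{equation}
By \eqref{eq:sum}, this expression is nonzero and determines $\gamma$ and $c$, even in characteristic $2$. The same holds at $Q_i$, with the signs of the exponents reversed. So the states do not depend on the basis.

For sets $A,B$ of $r+1$ integers, write $A\leq B$ if the $j$th smallest element of $A$ is at most that of $B$ for all $j$. Equivalently, there is a bijection $A\to B$ which decreases no element.

\begin{prop}\label{prop:node}
Let $(A,\gamma,c)$ and $(A',\gamma',c')$ be the states at $Q_i$ and $P_{i+1}$. Then $A\leq A'$ and $\gamma\leq\gamma'$. If $\gamma=\gamma'$, then $c=c'$.
\end{prop}

\begin{proof}
The inequality $A\leq A'$ is the compatibility condition for limit linear series \cite[Proposition 2.1]{eh2}, written in our normalization. Its proof does not use the characteristic.

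Write the completed local ring of $\cX$ at the node as $k[[w,y]]$, with $t=wy$, where $w$ is a local parameter on $Z_i$ and $y$ is one on $Z_{i+1}$. Trivialize $\sL$ there. Substituting $w=t/y$, we expand each element of $V$ as $\sum_{a\in\ZZ}f_a(t)y^a$, and hence
$$\widetilde q=\sum_{a,b\in\ZZ}f_{ab}(t)\,y_1^ay_2^b,\qquad f_{ab}\in k((t)).$$
Let $v(n)$ be the least $t$-adic valuation of an $f_{ab}$ with $a+b=n$. The expansion of $\widetilde q_{i+1}$ consists of the monomials for which $\val f_{ab}$ is least. The expansion of $\widetilde q_i$ consists of the monomials, now written $w_1^{-a}w_2^{-b}$, for which $\val f_{ab}+a+b$ is least.

Thus $\gamma'$ minimizes $v(n)$, while $\gamma$ minimizes $v(n)+n$. Adding the inequalities $v(\gamma')\leq v(\gamma)$ and $v(\gamma)+\gamma\leq v(\gamma')+\gamma'$ gives $\gamma\leq\gamma'$. If equality holds, both $c$ and $c'$ are read off from the coefficients of $t^{v(\gamma)}$ in the $f_{ab}$ with $a+b=\gamma$.
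\end{proof}

\section{A combinatorial potential}\label{sec:potential}

In this section $r\geq2$ is fixed, $A=\{a_0<\dots<a_r\}$ is any set of $r+1$ integers, and $\gamma$ is any integer.

\begin{notn}
Let $n(A,\gamma)$ be the number of pairs $j\leq l$ with $a_j+a_l=\gamma$, and set
$$\Pi(A,\gamma)=\sum_{\gamma'\leq\gamma}n(A,\gamma')+\sum_{j=0}^r(a_j-j)-\gamma-2.$$
\end{notn}

One should think of $\Pi$ as the expected number of parameters of a relation on the part of the chain already passed. It has one defect: it drops when $\gamma$ passes an integer which is not a sum of two elements of $A$. We repair this with a correction term.

\begin{defn}
List the integers by increasing distance from $\gamma/2+1/4$, and call this the \textbf{$\gamma$-order}. An integer is \textbf{low} if it is at most $\gamma/2$, and \textbf{high} otherwise. A \textbf{hole} is an integer not in $A$. For $h\geq1$, consider the elements of $A$ which come after the $h$th hole in the $\gamma$-order, and let $\phi_h$ be the number of low ones minus the number of high ones. Set
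$$\Theta(A,\gamma)=\frac12\sum_{h\geq r}\max\bigl(-2,\min(2,\phi_h)\bigr),$$
a finite sum. The \textbf{potential} is $\Psi=\Pi+\Theta$.

A \textbf{raise} replaces an element $a\in A$ by $a+1$, where $a+1\notin A$. It is \textbf{tight} if $\gamma-a\in A$ or $2a=\gamma-1$.
\end{defn}

\begin{ex}
Take $A=\{-1,1,3\}$. Then $n(A,3)=0$, and $\Pi$ falls from $0$ to $-1$ as $\gamma$ goes from $2$ to $3$. The $2$-order begins $1,2,0,3,-1,4$, and the $3$-order begins $2,1,3,0,4,-1$. So $\phi_2$ and $\phi_3$ both rise from $0$ to $1$, and $\Psi$ is unchanged.
\end{ex}

\begin{prop}\label{prop:potential}
The potential has the following properties.
\begin{enumerate}
\item A raise increases $\Psi(A,\gamma)$ by an amount between $0$ and $1$, and a tight raise leaves it unchanged. In particular, $A\leq B$ implies $\Psi(A,\gamma)\leq\Psi(B,\gamma)$.
\item $\Psi(A,\gamma+1)-\Psi(A,\gamma)\geq\max\bigl(n(A,\gamma+1)-1,\,0\bigr)$.
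\item $\Psi(\{0,\dots,r\},1)=-1$, and for every integer $D$,
$$\Psi(\{D-r,\dots,D\},2D-2)=(r-1)(D-r/2)-1.$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) Raising $a$ adds $1$ to $\sum(a_j-j)$. It lowers the number of pairs with sum at most $\gamma$ by $1$ if it is tight, and by $0$ otherwise. So $\Pi$ is unchanged by a tight raise, and increases by $1$ under any other.

Now consider $\Theta$. If $2a\in\{\gamma-1,\gamma\}$, the raise is tight, and $a$ and $a+1$ are the first two integers in the $\gamma$-order. Only $\phi_1$ can change, and it does not enter $\Theta$.

Otherwise, $a$ and $a+1$ are both low or both high, and $\gamma-a$ is of the other kind. These three integers are consecutive in the $\gamma$-order, with $\gamma-a$ in the middle. If $\gamma-a\in A$, the raise moves one hole past one low and one high element of $A$, so no $\phi_h$ changes. If $\gamma-a\notin A$, then either a high element moves from before two holes to after them, or a low element moves from after two holes to before them. Two of the $\phi_h$ decrease by $1$, so $\Theta$ decreases by an amount between $0$ and $1$.

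For the last assertion, if $A\leq B$ then $B$ is obtained from $A$ by raises, moving the largest elements first.

(2) The change in $\Pi$ is $n(A,\gamma+1)-1$. So we must show that $\Theta$ does not decrease, and that it increases by at least $1$ if $n(A,\gamma+1)=0$.

Group the integers into couples $a<b$ with $a+b=\gamma+1$. If $(\gamma+1)/2$ is an integer, it is left over, and comes first in both the $\gamma$-order and the $(\gamma+1)$-order. In both orders the members of a couple are adjacent, $a$ is low and $b$ is high. The only difference between the orders is that $a$ precedes $b$ in the first and follows it in the second. Hence $\phi_h$ increases by $1$ if the $h$th hole is coupled with an element of $A$, and is unchanged otherwise. In particular, $\Theta$ does not decrease.

If $n(A,\gamma+1)=0$, all $r+1$ elements of $A$ are coupled with holes. The last two of these holes have index $h\geq r$. In either order, at most two elements of $A$ come after each of them, so $|\phi_h|\leq2$ both before and after the change. Each of the two therefore adds $1/2$ to $\Theta$.

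(3) The $1$-order is $1,0,2,-1,3,-2,\dots$, and the $(2D-2)$-order is $D-1,D,D-2,D+1,D-3,\dots$. In both cases every element of $A$ is preceded by at most $r-2$ holes, so $\Theta=0$. The values of $\Pi$ are $2+0-1-2=-1$ and
\[
\binom{r+2}2-2+(r+1)(D-r)-2D=(r-1)(D-r/2)-1.\qedhere
\]
\end{proof}

\section{Crossing the chain}\label{sec:local}

We return to Situation \ref{sit:chain}. For a subfield $K\subseteq k$, write $K(c)$ for the field generated over $K$ by the ratios of the entries of $c$.

\begin{defn}
For the state $(A,\gamma,c)$ at $P_i$, let $\tau=\trdeg(k_{i-1}(c)/k_{i-1})$. For the state at $Q_i$, let $\tau=\trdeg(k_i(c)/k_i)$. In both cases, the \textbf{slack} of the state is
$$\sigma=\Psi(A,\gamma)-\tau.$$
\end{defn}

We will show that the slack never decreases along $P_1,Q_1,\dots,P_N,Q_N$. When we compare two consecutive states, primes refer to the later one.

By \eqref{eq:sum}, the point $c$ lies in a projective space of dimension $n(A,\gamma)-2$ defined over the prime field. Thus
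\begin{equation}\label{eq:tau}
0\leq\tau\leq n(A,\gamma)-2.
\end{equation}
If $\gamma'>\gamma$, Proposition \ref{prop:potential}(2) gives $\Psi(A',\gamma')\geq\Psi(A',\gamma)+n(A',\gamma')-1$. Combining this with \eqref{eq:tau} for both states, we obtain
\begin{equation}\label{eq:jump}
\sigma'-\sigma\geq1+\Psi(A',\gamma)-\Psi(A,\gamma)\qquad\text{if }\gamma'>\gamma.
\end{equation}
We will also use the following consequence of the additivity of transcendence degree. If $c$ belongs to the state at $P_i$, and the parameter of $Z_i$ is algebraic over $k_{i-1}(c)$, then
\begin{equation}\label{eq:drop}
\trdeg(k_i(c)/k_i)=\tau-1.
\end{equation}

\begin{prop}\label{prop:rational}
Across a node, or across a component of type \textup{(R)}, we have $\sigma'\geq\sigma$. Across a component of type \textup{(M)}, we have $\sigma'\geq\sigma+1$.
\end{prop}

\begin{proof}
On a rational component $\sL$ is trivial, so the elements of $V_i$ are Laurent polynomials in the standard coordinate $y$. Their left and right slopes are their lowest and highest degrees, so $A\leq A'$. Likewise, $\gamma$ and $\gamma'$ are the lowest and highest total degrees of $\widetilde q_i$. Thus $\gamma\leq\gamma'$, and if they are equal then $\widetilde q_i$ is homogeneous and $c=c'$. By Proposition \ref{prop:node}, the same conclusions on $A$, $\gamma$ and $c$ hold at a node.

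In all cases $\Psi(A',\gamma)\geq\Psi(A,\gamma)$. If $\gamma'>\gamma$, then \eqref{eq:jump} gives $\sigma'\geq\sigma+1$. If $\gamma'=\gamma$, then $\tau'\leq\tau$, and so $\sigma'\geq\sigma$.

Finally, suppose $\gamma'=\gamma$ on a component of type (M). As $\widetilde q_i$ is given by \eqref{eq:leading}, $\widetilde q_i(y,1)$ is, up to scalar, a nonzero Laurent polynomial with coefficients in $k_{i-1}(c)$. It vanishes at $\zeta_i$. So $\tau'=\tau-1$ by \eqref{eq:drop}, and $\sigma'\geq\sigma+1$.
\end{proof}

\begin{prop}\label{prop:elliptic}
Across a component of type \textup{(E)}, we have $\sigma'\geq\sigma$.
\end{prop}

\begin{proof}
Write $P=\delta$ and $Q=-\delta$ for the marked points of $Z_i=J$, and $\sL|_{Z_i}\cong\sO(R)$ with $R\in J(k)$. Let $s_j$ have left slope $a_j$ and right slope $a_j'$. Since the degree is $1$, we have $a_j'\geq a_j-1$. If equality holds, the divisor of $s_j$ is $a_jP-(a_j-1)Q$, so $R=(2a_j-1)\delta$ in the group law. As $\delta$ is not torsion, this happens for at most one $j$. In that case we call $s_j$ \textbf{special}, and write $b=a_j$.

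\textbf{Step 1: the change in potential.} We claim that
\begin{equation}\label{eq:minus-one}
\Psi(A',\gamma)\geq\Psi(A,\gamma)-1,
\end{equation}
and that $\Psi(A',\gamma)\geq\Psi(A,\gamma)$ unless
\begin{equation}\label{eq:bad}
\text{there is a special section,}\qquad\gamma-b+1\notin A',\qquad\text{and}\qquad\gamma\neq2b-1.
\end{equation}
If there is no special section, then $A\leq A'$. Suppose there is one. If some $s_l$ has right slope $b$, then $a_l\leq b-1$, and exchanging the right slopes of $s_l$ and of the special section shows again that $A\leq A'$. Otherwise, raising $b-1$ in $A'$ gives a set $B\geq A$, and this raise is tight unless \eqref{eq:bad} holds. The claim follows from Proposition \ref{prop:potential}(1).

\textbf{Step 2: reduction to constant weight.} At least two terms of $q_i$ have left weight $\gamma$, and they have no common factor. So one of them has no special factor, and its right weight is at least $\gamma$. Hence $\gamma'\geq\gamma$. If $\gamma'>\gamma$, we are done by \eqref{eq:jump} and \eqref{eq:minus-one}.

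Assume from now on that $\gamma'=\gamma$. By Step 1, it suffices to show that $\tau'\leq\tau$, and that $\tau'\leq\tau-1$ when \eqref{eq:bad} holds.

\textbf{Step 3: transport of the coefficients.} Call a term \textbf{ordinary} if it has no special factor. We have just seen that there is at least one. Every term has left weight at least $\gamma$ and right weight at most $\gamma$. So an ordinary term $s_js_l$ has $a_j'=a_j$, $a_l'=a_l$ and $a_j+a_l=\gamma$. It contributes nonzero entries $c_u$ and $c_u'$ with the same index $u=|a_j-a_l|$. Let $U$ be the set of these indices.

Away from $P$ and $Q$, the section $s_j$ has a single zero, at the point $R-2a_j\delta$. Set $O=R-\gamma\delta$. Viewed as a section of the degree-$2$ line bundle $\sL^{\otimes2}|_{Z_i}(-\gamma P+\gamma Q)$, the term of index $u\in U$ vanishes exactly at $O\pm u\delta$. This bundle is the pullback of $\sO(1)$ under the function $\xi(z)=x(z-O)$. We choose the coordinate $x$ to be finite at $P-O$, at $Q-O$, and at $u\delta$ for $u\in U$. Up to a common factor, the ordinary terms are then
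\begin{equation}\label{eq:terms}
c_u\,\frac{\xi-x(u\delta)}{\xi(P)-x(u\delta)},\qquad u\in U.
\end{equation}
Evaluating at $Q$ and rescaling $c'$, we get
\begin{equation}\label{eq:transport}
c_u'=c_u\,\frac{\xi(Q)-x(u\delta)}{\xi(P)-x(u\delta)},\qquad u\in U.
\end{equation}

\textbf{Step 4: the case with no special section.} All terms are ordinary, so the sum of the expressions \eqref{eq:terms} is zero. Taking the coefficient of $\xi$ gives
$$\sum_{u\in U}\frac{c_u}{\xi(P)-x(u\delta)}=0.$$
The values $x(u\delta)$ are distinct, so this is a nontrivial equation for $\xi(P)$ over $k_i(c)$. Therefore the point $P-O$ is algebraic over $k_i(c)$, and so is $Q-O=(P-O)-2\delta$. By \eqref{eq:transport}, $c'$ is algebraic over $k_i(c)$. Thus $\tau'\leq\trdeg(k_i(c)/k_i)\leq\tau$.

\textbf{Step 5: the case with a special section.} Now $R=(2b-1)\delta$, so
$$\xi(Q)=x(u_0\delta),\qquad\xi(P)=x(u_1\delta),\qquad\text{where }u_0=|\gamma-2b|,\quad u_1=|\gamma-2b+2|.$$
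The ratios in \eqref{eq:transport} therefore lie in $k_i$. At most one term of right weight $\gamma$ has a special factor, so $c'$ has at most one nonzero entry with index outside $U$. That entry is determined by \eqref{eq:sum}. Hence $k_i(c')\subseteq k_i(c)$, and again $\tau'\leq\trdeg(k_i(c)/k_i)\leq\tau$.

Suppose finally that \eqref{eq:bad} holds. Since $\gamma-b+1\notin A'$, no term of right weight $\gamma$ has a special factor. Since $\gamma\neq2b-1$, we have $|u_0-u_1|=2$. Moreover $u_0,u_1\notin U$, because ordinary terms vanish at neither $P$ nor $Q$ as sections of the degree-$2$ bundle. So \eqref{eq:sum} for $c'$ reads
$$\sum_{u\in U}c_u\lambda_u(\delta)=0.$$
By Proposition \ref{prop:nondegen}, $\sum_{u\in U}c_u\lambda_u$ is a nonzero rational function on $J$, defined up to scalar over $k_{i-1}(c)$. Thus $\delta$ is algebraic over $k_{i-1}(c)$, and \eqref{eq:drop} gives $\tau'\leq\tau-1$.
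\end{proof}

\begin{thm}\label{thm:chain}
In Situation \ref{sit:chain}, we have $m\leq\epsilon(g,r,d)$.
\end{thm}

\begin{proof}
The sections of $V_1$ are regular at $P_1$. So the state there has $A\geq\{0,\dots,r\}$, and $n(A,\gamma)\geq2$ forces $\gamma\geq2$. By Proposition \ref{prop:potential} and \eqref{eq:tau},
$$\Psi(A,\gamma)\geq\Psi(A,1)+n(A,\gamma)-1\geq n(A,\gamma)-2\geq\tau.$$
Thus the slack at $P_1$ is nonnegative. By Propositions \ref{prop:rational} and \ref{prop:elliptic}, the slack at $Q_N$ is at least $m$.

The sections of $V_N$ have right slope at most $D$. So the state at $Q_N$ has $A\leq\{D-r,\dots,D\}$, and $n(A,\gamma)\geq2$ forces $\gamma\leq2D-2$. By Proposition \ref{prop:potential} again,
\[
m\leq\Psi(A,\gamma)\leq\Psi(\{D-r,\dots,D\},2D-2)=\epsilon(g,r,d).\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

For a smooth curve $X$, let $\cI^r_d(X)$ be the set of triples $(L,V,[q])$ with $(L,V)\in G^r_d(X)$ and $q$ a relation. It is closed in a projective bundle over $G^r_d(X)$. Sending a triple to the divisor of $\widetilde q$ defines a morphism from $\cI^r_d(X)$ to the Hilbert scheme of $X\times X$. This divisor determines $L\boxtimes L$, hence $L$, and then it determines $[q]$. We thus identify $\cQ^r_d(X)$ with the image, a closed subset of the Hilbert scheme.

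The construction can be made in families, and gives a proper family. So $\dim\cQ^r_d(X)$ is upper semicontinuous in $X$, and nonemptiness is a closed condition.

\begin{lem}\label{lem:points}
If $\cQ^r_d(X)$ has a component of dimension at least $m$, then any $m$ points of $X\times X$ lie on the divisor of $\widetilde q$ for some $(L,[q])\in\cQ^r_d(X)$.
\end{lem}

\begin{proof}
Let $T\subseteq\cQ^r_d(X)$ be closed and irreducible of positive dimension, and let $z\in X\times X$. The union of the divisors in $T$ is closed, because $T$ is complete. If it were not all of $X\times X$, these divisors would have only finitely many possible components, with bounded multiplicities, and $T$ would be finite. So the divisors in $T$ through $z$ form a nonempty set. This set is the zero locus of a section of a line bundle on $T$, so it has codimension at most $1$. The lemma follows by induction on $m$.
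\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $g,r,d$, and let $m=\max(\epsilon(g,r,d)+1,0)$. By semicontinuity and the irreducibility of the moduli of curves, it suffices to find one smooth curve of genus $g$, over some extension of $k_0$, for which $\cQ^r_d$ has no component of dimension at least $m$.

Take a chain $X_0$ as in Situation \ref{sit:chain}, with $g$ components of type (E) and $m$ of type (M). Choose a smoothing over $k[[t]]$, with sections $\mathbf Q,p_i,p_i'$. Suppose that $\cQ^r_d$ of the geometric generic fiber has a component of dimension at least $m$. By Lemma \ref{lem:points}, some $\fg^r_d$ has a relation $q$ with $\widetilde q(p_i,p_i')=0$ at all $m$ pairs.

These data are defined over a finite extension of $k((t))$, which is again a field of Laurent series over $k$. We make this base change and resolve the singularities of the total space, which only inserts components of type (R). We are then in Situation \ref{sit:chain}, and Theorem \ref{thm:chain} gives $m\leq\epsilon(g,r,d)$, a contradiction.
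\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smrc}]
By the Gieseker--Petri theorem (\cite{gie}; see also \cite{jp1} for a proof in any characteristic), the Petri map of every line bundle on $X$ is injective. Hence $G^r_d(X)$ is smooth of dimension $\rho$, and $H^1(X,L^{\otimes2})=0$ whenever $h^0(L)\geq2$. So \eqref{eq:mult} is a map of vector bundles on $G^r_d(X)$, of ranks $\binom{r+2}2$ and $2d+1-g$. Every component of its degeneracy locus has dimension at least $\rho-1-|\Delta|=\epsilon(g,r,d)$.

This locus is the image of $\cI^r_d(X)$, and the fibers are the projectivized kernels. For the first two assertions it therefore suffices to show that the part of $\cI^r_d(X)$ over $G^\circ$ has dimension at most $\epsilon(g,r,d)$.

Given $(L,V,[q])$, let $V_q\subseteq V$ be the smallest subspace with $q\in\Sym^2V_q$, and let $e=\dim V/V_q$. Where $V$ is complete, or where $e=0$, the map to $\cQ^r_d(X)$ is injective, and Theorem \ref{thm:main} applies directly.

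It remains to treat the strata with fixed $e\geq1$ and fixed $h=h^1(L)\leq1$. A binary quadratic form is a product of linear forms, and so cannot be a relation. Thus $\dim V_q\geq3$, that is, $r-e\geq2$. The stratum maps to $\cQ^{r-e}_d(X)$, with fibers Grassmannians of dimension $e(h^0(L)-r-1)=e(d-g-r+h)$. Theorem \ref{thm:main} now gives the required bound, because
$$\epsilon(g,r,d)-\epsilon(g,r-e,d)=e(d-g-r)+\binom{e+1}2\geq e(d-g-r+h).$$

Finally, suppose $\rho<r-2$. Then $s=g-d+r\geq0$, and the Brill--Noether number of a $\fg^{r+1}_d$ is $\rho-(r+s+2)<0$. So every $\fg^r_d$ on $X$ is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maps}]
By deformation theory, every component has dimension at least $\chi(f^*T_Q)=(r-1)(d+1-g)$. A nondegenerate map $f$ determines a $\fg^r_d$, say $(L,V)$, and the equation of $Q$ gives a relation $q$. Since $Q$ is not a cone, $V=V_q$. So the fibers of the map $f\mapsto(L,[q])\in\cQ^r_d(X)$ are orbits of the group of projective automorphisms of $Q$, which has dimension $\binom{r+1}2$. Since
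$$\epsilon(g,r,d)+\binom{r+1}2=(r-1)(d+1-g),$$
both assertions follow from Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
Theorem \ref{thm:chain} places no condition on the direction of approach to the chain. Suppose $g\geq2$ and $d\leq g+r/2$, and take $m=0$. Then no one-parameter smoothing of the chain has a $\fg^r_d$ with a relation on its generic fiber. Hence the closure in $\overline{\cM}_g$ of the locus of curves with such a series does not contain a general chain of genus-$1$ curves. For $r=6$ and $d=g+3$, this is proved in \cite{lotz} when $g=22$; the argument given there for $g=23$ uses special directions of approach.
\end{rem}

\end{document}
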